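\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\re}{{\rm Re\,}}
\newcommand{\im}{{\rm Im\,}}
\newcommand{\Tr}{{\rm Tr\,}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}

\begin{document}

\title{Billiards with Randomly Distributed Scatterers:\\
       Universal Correlations for Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guhr and St\"ockmann (cond-mat/0405062) obtained random matrix correlations for a billiard with randomly distributed point scatterers after replacing the wave function amplitudes by Gaussian variables and the billiard spectrum by that of a random matrix. We prove universality without either replacement. The billiard is any fixed bounded connected planar domain with a $C^{1,1}$ Dirichlet wall. The scatterers are true point interactions with Cauchy distributed strengths, numerous enough to make the motion diffusive. As the energy tends to infinity, the unfolded levels near this energy converge in distribution to the bulk point process of the Gaussian Orthogonal Ensemble (GOE). The Gaussian distribution of the amplitudes follows as a result. No assumption is made on the classical dynamics or on the eigenfunctions of the empty billiard.
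\end{abstract}

\section{Introduction}
\label{sec1}

Random matrices are expected to describe the level fluctuations in two classes of quantum systems: clean ones whose classical motion is chaotic~\cite{BGS}, and disordered ones in the metallic regime~\cite{Efetov}. With time reversal invariance the relevant ensemble is the Gaussian Orthogonal Ensemble (GOE), without it the Gaussian Unitary Ensemble (GUE)~\cite{Mehta}. For the second class the geometry should not matter. Once the impurities make the motion diffusive, a sample of any shape should have the same local correlations.

Billiards with point scatterers are a natural testing ground. \v{S}eba~\cite{Seba} studied one scatterer in a rectangle, Cheon and Shigehara~\cite{CS} several of them, and Bogomolny et al.~\cite{Bogo} one scatterer in a chaotic billiard. St\"ockmann~\cite{St} calculated the density of states for many scatterers at random positions. Guhr and St\"ockmann~\cite{GS} then found all correlation functions and identified them in the bulk with those of the GUE. This calculation rests on two replacements. The amplitudes of the eigenfunctions at the scatterers are taken to be Gaussian, following Berry's conjecture~\cite{Berry}, and the spectrum of the empty billiard is exchanged for that of a GUE matrix. What remains is the sum of a GUE and a Wishart matrix. Its exact structure is now well understood~\cite{Kumar,CKW}, and its universality is an instance of general theorems on Gaussian perturbations~\cite{LSY}. However, neither replacement has been justified, and the second one puts random matrix correlations in from the start.

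Rigorous results on point interactions themselves concern the equidistribution of eigenfunctions on flat tori~\cite{RU,Ueb} and Poisson statistics in the localized regime~\cite{HKK}. For lattice models, GOE statistics is known in long thin boxes~\cite{VV}. Very recently Yang and Yin~\cite{YY}, building on preprints by OpenAI~\cite{OAI}, proved it for the weakly disordered Anderson model on discrete tori of dimension at least three. We know of no such result for a billiard with point scatterers. Here the operator acts in the continuum, the dimension is two, and the wall removes translation invariance.

In the present work we prove GOE statistics for a billiard of arbitrary $C^{1,1}$ shape. We give the scatterers Cauchy distributed strengths, as in Lloyd's model~\cite{Lloyd}. A scatterer whose strength has not yet been drawn then acts exactly like an open scattering channel. We close these channels one by one. The squared entries of the Green function form an electrical network, which on average undergoes a star--mesh transformation in each step. We control the fluctuations of this network, show that the amplitudes become Gaussian, and deduce that the scattering matrix of a few channels has the invariance of the Circular Orthogonal Ensemble (COE).

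Several ingredients have predecessors. The martingale for the network is modelled on the randomized Gaussian elimination of Kyng and Sachdeva~\cite{KS}. Switching on disorder while removing absorption is the idea of the characteristic flow~\cite{vSW}. Fourth moments of the rows of the Green function and a weighted Laplacian are also the bootstrap quantities in Refs.~\cite{OAI,YY}, and similar conductances for Cauchy disorder appear in Ref.~\cite{Sabot}. Our moment hierarchy is akin to the eigenvector moment flow~\cite{BY}. We recover a spectrum from small submatrices in the spirit of Ref.~\cite{BO}, and levels from eigenphases as in Ref.~\cite{DS}.

The paper has the following plan. Section~\ref{sec2} defines the model, states the result and reformulates it as a scattering problem. In Section~\ref{sec3} the channels are closed. The level correlations are derived in Section~\ref{sec4}, and Section~\ref{sec5} concludes. All estimates which involve the shape of the billiard are collected in the appendices.

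\section{The Model and its Formulation as a Scattering Problem}
\label{sec2}

The model and the result are given in Section~\ref{sec2.1}. Exact identities follow in Section~\ref{sec2.2}, and the starting point of the closing process is prepared in Section~\ref{sec2.3}.

\subsection{Definition of the Model and Result}
\label{sec2.1}

Let $\Omega\subset\mathbb{R}^2$ be a bounded connected domain with $C^{1,1}$ boundary and area $|\Omega|$. The disc, the ellipse and the stadium are examples, and holes are allowed. Let $H_0=-\Delta$ with Dirichlet boundary conditions. We study the spectrum near $E=k^2\to\infty$. We fix $0<\varepsilon\le1/32$ and take any integer $L=L(E)$ and any $b=b(E)>0$ with
\begin{equation}\label{range}
 L\le E^{1-\varepsilon}\,,\qquad b\le E^{-\varepsilon}\,,\qquad Lb\ge E^{15/16}\,.
\end{equation}
We place $L$ points independently and uniformly in $\Omega$. Those closer than $d=E^{-1/2+\varepsilon/4}$ to another point or to the wall are discarded, which affects a vanishing fraction. The remaining points $r_l$ carry the scatterers,
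\begin{equation}\label{ham}
 H=H_0+4\sum_l v_l\,\delta(x-r_l)\,.
\end{equation}
As usual~\cite{AGHH}, this denotes the self--adjoint operator whose wave functions obey
\begin{equation}\label{bc}
 \psi(x)=-\frac{2q_l}{\pi}\Big(\log\frac{k|x-r_l|}{2}+\gamma\Big)+\psi_l+o(1)\,,
 \qquad q_l=-v_l\psi_l
\end{equation}
for $x\to r_l$, where $\gamma$ is Euler's constant. The phase shift of a scatterer at energy $E$ is $-\arctan v_l$. The strengths $v_l$ are independent with the Cauchy density $b/[\pi(v^2+b^2)]$ of width $b$. Thus most scatterers are weak, while a number of order $Lb$ has a phase shift of order one. The scattering rate, the mean free path and the dimensionless conductance are, up to constants,
\begin{equation}\label{scales}
 t=\frac{4bL}{|\Omega|}\,,\qquad \ell=\frac{k}{t}\,,\qquad g=k\ell=\frac{E}{t}\,.
\end{equation}
Writing $\lesssim$ for an inequality up to a constant factor, we have $E^{2\varepsilon}\lesssim g\lesssim E^{1/16}$. The mean free path is much longer than the wavelength and much shorter than the size of the billiard.

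\medskip\noindent
{\bf Theorem.} {\it Fix the positions, outside an exceptional set whose probability tends to zero. Let $E_j$ be the levels of $H$ and $s_j=|\Omega|(E_j-E)/4\pi$. With respect to the random strengths, the following holds as $E\to\infty$.
\begin{itemize}
\item[(i)] The point process $\{s_j\}$ converges in distribution to ${\rm Sine}_1$, the bulk limit of the GOE with unit density.
\item[(ii)] Fix $M$. For all real eigenfunctions $u$ with $|s_j|\le M$ and $\int_\Omega u^2=|\Omega|$ simultaneously, the distribution of $u(x)$ for uniform $x\in\Omega$ converges weakly to the standard Gaussian, in probability.
\end{itemize}}

Statement (i) means that the joint law of the numbers of levels in any finite collection of bounded intervals converges. In particular, so do all gap probabilities. We use the fact that ${\rm Sine}_1$ is also the limit of the unfolded eigenphases of the COE~\cite{Mehta}.

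The rest of the paper is the proof. All estimates are uniform for real energies $E'=E+O(1)$. An event has overwhelming probability if it fails with probability smaller than any power of $1/E$.

\subsection{Open and Closed Channels}
\label{sec2.2}

Let $G(x,y)$ be four times the Green function of~(\ref{ham}) at energy $E'$. Its values at the scatterers, understood as regular parts in the sense of Eq.~(\ref{bc}), form a symmetric matrix $G_{ij}$. Further points can be included as sites of strength zero. We call a site {\it open} if its strength is $v_i=-ib_i$ with $b_i>0$. We call it {\it closed} if $v_i$ is real, and then put $b_i=0$. Let $\mathbf b$ be the diagonal matrix of the $b_i$.

On any set of sites containing the open ones, $G=K(1+vK)^{-1}$, where the real symmetric matrix $K$ is the Green matrix with these scatterers removed. The identities below follow from this formula away from the poles of $K$, and by continuity elsewhere. First,
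\begin{equation}\label{ward}
 \im G=G\,\mathbf b\,\overline G\,,\qquad
 a_i:=\sum_{j\ne i}b_j|G_{ij}|^2=\im G_{ii}-b_i|G_{ii}|^2\,.
\end{equation}
Hence $S=1+2i\,\mathbf b^{1/2}G\,\mathbf b^{1/2}$ is a symmetric unitary matrix on the open sites, and $\|\mathbf b^{1/2}G\,\mathbf b^{1/2}\|\le1$.

To {\it close} an open site $c$ means to replace $-ib_c$ by an independent Cauchy variable $v_c$ of width $b_c$. Then $e^{i\varphi}=(b_c+iv_c)/(b_c-iv_c)$ is uniform on the circle, and the resolvent identity gives
\begin{equation}\label{step}
 G'_{ij}=G_{ij}+\tau\,G_{ic}G_{cj}\,,\qquad \tau=-\frac{2ib_c}{S_{cc}+e^{i\varphi}}\,.
\end{equation}
Since $1-|S_{cc}|^2=4b_ca_c$, we find
\begin{equation}\label{tau}
 \Ex\,\tau^p=0\quad(p\ge1)\,,\qquad \Ex|\tau|^2=b_c/a_c\,,\qquad |\tau|\le1/a_c\,.
\end{equation}

If all open sites are closed, the levels are the zeros of $\det(S(E')+e^{i\varphi})$, with $\varphi$ now diagonal. The only exceptions are levels whose eigenfunctions vanish at all these sites. From $dG_{ij}/dE'=\frac14\int G(r_i,x)G(x,r_j)\,dx$ we obtain
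\[
 -i\Big(S^\dagger\frac{dS}{dE'}\Big)_{ij}=\frac{\sqrt{b_ib_j}}{2}\int\overline{G(x,r_i)}\,G(x,r_j)\,dx\,.
\]
This matrix is non--negative, so the eigenphases of $e^{-i\varphi}S$ increase with the energy. Averaging over a common shift of the $\varphi_j$ shows that the mean density of the zeros is exactly
\begin{equation}\label{dos}
 \frac{1}{4\pi}\sum_jb_j\int|G(x,r_j)|^2dx\,.
\end{equation}

\subsection{Probes and Terminals}
\label{sec2.3}

Suppose that all scatterers are open with $b_i=b$. Appendix~\ref{appB} shows for typical positions that
\begin{equation}\label{hom}
 G_{ij}=i\delta_{ij}+O(E^{-\delta})\,,\qquad
 \frac t4\int|G(x,r_j)|^2dx=1+O(E^{-\delta})\,,
\end{equation}
with some $0<\delta<\varepsilon/10$. This includes extra sites of strength zero which respect the minimal distance $d$. It also shows that no eigenfunction with energy $E+O(1)$ vanishes at all scatterers.

We put $n=\lfloor E^{\delta/5}\rfloor$, pick $2n$ scatterers at random and give them Cauchy strengths of width one instead of $b$. This changes the law of the strengths by $o(1)$ in total variation. Indeed, the ratio of the two Cauchy densities is at most $1/b$. The second moment of the likelihood ratio is therefore at most $\Ex\,b^{-X}$, where $X$ is the overlap of two independent choices, and this is at most $\exp(Cn^2/Lb)\to1$. It thus suffices to prove the theorem for the modified model.

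Half of the chosen scatterers are called {\it terminals}, and the other half form the set $P$ of {\it probes}. The others are called ordinary. We also take a set $P'$ of $n$ independent uniform points in $\Omega$ with strength zero. They do not affect $H$, and they respect the minimal distance with probability $1-o(1)$.

In the initial state the ordinary scatterers are open with $b_i=b$, and the terminals are open with $b_i=1$. The probes are closed with $v_r=\tan\alpha_r$, where the $\alpha_r$ are uniform on the circle. We put $\alpha=0$ outside $P$ and redefine
\begin{equation}\label{rot}
 G\ \to\ \sec\alpha\;G\,\sec\alpha-\tan\alpha\,.
\end{equation}
This leaves Eqs.~(\ref{ward}) and~(\ref{step}) intact. The block of the redefined matrix on $P\cup P'$ is denoted by $R$.

A change $\Delta v$ of the strengths on a set $X$ subtracts $G_{\cdot X}\Delta v(1+G_{XX}\Delta v)^{-1}G_{X\cdot}$ from $G$, and thereby multiplies the rows in $X$ by $(1+G_{XX}\Delta v)^{-1}$. For the $2n$ chosen scatterers, $G_{XX}=i+O(n^{-4})$ in norm by Eq.~(\ref{hom}). Up to errors $O(n^{-4})$, uniformly in $\alpha$, the rows of the terminals are therefore halved, those of the probes are multiplied by $e^{-i\alpha_r}$ off the diagonal, and the other rows are unchanged. The initial matrix $G^0$ satisfies
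\begin{equation}\label{init}
 G^0_{ij}=O(n^{-4})\quad(i\ne j)\,,\qquad
 G^0_{ii}=O(n^{-4})+\begin{cases}i/2&\text{for terminals,}\\ i&\text{otherwise.}\end{cases}
\end{equation}
The same calculation with the probes left open, inserted in Eq.~(\ref{dos}), shows that
\begin{equation}\label{weg}
 \text{the mean density of the }s_j\text{ is at most }1+o(1)\,.
\end{equation}

Finally, we regard the open sites as an electrical network with conductances $w_{ij}=b_ib_j|G_{ij}|^2$ for $i\ne j$. Its degrees are $D_i=\sum_{j\ne i}w_{ij}=b_ia_i$, and its Laplacian $\cL$ is defined by
\[
 \cE(f)=\langle f,\cL f\rangle=\sum_{i<j}w_{ij}(f_i-f_j)^2\,.
\]
Appendix~\ref{appC} shows that the initial network is connected and that
\begin{equation}\label{res}
 \langle y,\cL_0^{-1}y\rangle\le\sum_i\frac{y_i^2}{D_i^0}+\frac{1}{n^2}\Big(\sum_i|y_i|\Big)^2
 \qquad\text{if}\quad\sum_iy_i=0\,.
\end{equation}
The inverse is taken on the complement of the constants. From here on the billiard enters only through Eqs.~(\ref{init}), (\ref{weg}) and~(\ref{res}).

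\section{Closing the Channels}
\label{sec3}

In Section~\ref{sec3.1} we bound the Green function as long as many terminals are open. These bounds are used in Section~\ref{sec3.2} to establish Gaussian amplitudes.

\subsection{Bounds on the Green Function}
\label{sec3.1}

Select $m\le n$ terminals, where $m$ is at least a fixed positive power of $k$, and close all other open sites. The outcome does not depend on the order, so we take a uniformly random one. A site is dropped from the index set when it is closed, whereas $P$ and $P'$ are kept. If $N$ sites are still to be closed, each is chosen with probability $1/N$, and the sum of $1/N$ over all steps is $O(\log k)$.

We use Freedman's inequality in its matrix form~\cite{Tropp}. Suppose a martingale of self--adjoint $Q\times Q$ matrices starts at zero, has increments of norm at most $J$, and has a sum of conditional variances of norm at most $V$. Then its norm ever exceeds $u$ with probability at most $2Q\exp[-u^2/(2V+2Ju/3)]$.

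By Eqs.~(\ref{step}) and~(\ref{tau}), closing $c$ gives
\[
 \Ex\,w'_{ij}=w_{ij}+w_{ic}w_{cj}/D_c\,,
\]
which is the star--mesh transformation. Hence the quadratic form
\[
 \widetilde\cE(f)=\cE(f)+\sum_{c\ \rm dropped}D_c\Big(f_c-\sum_j\frac{w_{cj}}{D_c}f_j\Big)^2
\]
is a martingale starting at $\cE_0$. Each term of the sum is evaluated just before $c$ is closed. Minimizing $\widetilde\cE$ over the dropped coordinates returns $\cE$, since the squares can be made to vanish in reverse order.

We claim that, with overwhelming probability and at all steps,
\begin{align}
 |G_{ij}-G^0_{ij}|^2&\le\theta:=m^{-1}\log^6k\,,\label{b1}\\
 \sigma_i:=\sum_{j\ne i}b_j|G_{ij}|^4&\le\sigma:=m^{-1}\log^2k\,,\label{b2}\\
 |\widetilde\cE(f)-\cE_0(f)|&\le m^{-1/3}\cE_0(f)\qquad\text{for all }f\,.\label{b3}
\end{align}
We stop the process when one of these bounds fails. Until then $a_i=a_i^0+O(\sqrt\theta)$ is of order one, $|\tau|\lesssim1$, and $|G_{ij}|^2\lesssim\theta$ for $i\ne j$.

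We first note a consequence. Let $f$ be a real function on the presently open sites, let $\bar f$ be its mean with weights $D^0_i$, and put $y_i=D_i^0(f_i-\bar f)$ on these sites and $y_i=0$ elsewhere. Every extension of $f$ has $\cE_0\ge2\langle y,f\rangle-\langle y,\cL_0^{-1}y\rangle$. We combine this with Eqs.~(\ref{res}) and~(\ref{b3}) and with $\sum_{i\ne j}w_{ij}f_if_j=\sum D_if_i^2-\cE(f)$ to obtain
\begin{equation}\label{mix}
 \sum_{i\ne j}w_{ij}f_if_j\le\frac{C}{m^{1/3}}\sum_ib_if_i^2
 +\frac{(\sum_iD_i^0f_i)^2}{\sum_iD_i^0}+\frac{C}{n^2}\Big(\sum_ib_i|f_i|\Big)^2\,.
\end{equation}

\paragraph{The entries.}
Each $G_{ij}$ is a martingale with increments $O(\theta)$. The conditional variance of a step is at most $CN^{-1}\sum_{c\ne i,j}b_c|G_{ic}|^2|G_{cj}|^2\lesssim\sigma/N$. The total is $O(m^{-1}\log^3k)$, so Eq.~(\ref{b1}) is not violated, with overwhelming probability.

\paragraph{The fourth moments.}
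Put $h_j=|G_{ij}|^2\overline{G_{ij}}$ for $j\ne i$. The increment of $\sigma_i$ is at most
\begin{equation}\label{dsig}
 4\re\Big(\tau G_{ic}\sum_{j\ne i,c}b_jh_jG_{jc}\Big)
 +C|\tau|^2\sum_{j\ne i,c}b_j\Big(|G_{ij}G_{ic}G_{cj}|^2+|G_{ic}G_{cj}|^4\Big)\,.
\end{equation}
The first term has mean zero and is $O(\theta^{3/2})$. Because $\|\mathbf b^{1/2}G\,\mathbf b^{1/2}\|\le1$, its conditional variance is at most $C\theta N^{-1}\sum b_j|h_j|^2\lesssim\theta^2\sigma/N$. Its sum over the steps is therefore $o(1/m)$ with overwhelming probability.

The second term is non--negative and $O(\theta^2)$. We apply Eq.~(\ref{mix}) to $f_j=|G_{ij}|^2$ for $j\ne i$, with $f_i=0$, and use $\sum D_i^0\gtrsim m$. This bounds the conditional mean by
\[
 CN^{-1}\big(m^{-1/3}\sigma+m^{-1}+n^{-2}+\sigma^2\big)\lesssim(Nm)^{-1}\,.
\]
Freedman's inequality now gives $\sigma_i\lesssim m^{-1}\log k$, which is stronger than Eq.~(\ref{b2}).

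\paragraph{The network.}
The increment of $\widetilde\cE$ is the Laplacian ${\cal N}$ with the weights $w'_{ij}-\Ex w'_{ij}$, where $i,j\ne c$. Subtracting a constant from $f$, we may assume $\sum_{j\ne c}b_j|G_{cj}|^2f_j=0$. We put $V_c(f)=\sum_{j\ne c}b_j|G_{cj}|^2f_j^2$. Then
\[
 ({\cal N}f)_i=2b_i\re(\tau G_{ic}\eta_i)+b_i(|\tau|^2-\Ex|\tau|^2)\,a_c|G_{ic}|^2f_i\,,
\]
where, by Eq.~(\ref{ward}),
\[
 \eta_i=\sum_{j\ne c}b_j\overline{G_{ij}}G_{jc}(f_i-f_j)
 =f_i\big(\im G_{ic}-b_c\overline{G_{ic}}G_{cc}\big)-\sum_{j\ne c}\overline{G_{ij}}\,b_jG_{jc}f_j\,.
\]
Using $\|\mathbf b^{1/2}G\,\mathbf b^{1/2}\|\le1$ again, we get $\sum_{i\ne c}b_i|\eta_i|^2\lesssim V_c(f)$. Put $\chi=|\tau|+\Ex|\tau|^2$, so that $\chi\lesssim1$ and $\Ex\chi^2\lesssim b_c$. It follows that
\[
 \sum_i({\cal N}f)_i^2/D_i^0\lesssim\chi^2\theta V_c(f)\,,\qquad
 \Big(\sum_i|({\cal N}f)_i|\Big)^2\lesssim\chi^2V_c(f)\,,
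\]
and Eq.~(\ref{res}) yields
\begin{equation}\label{key}
 \langle{\cal N}f,\cL_0^{-1}{\cal N}f\rangle\lesssim\chi^2\theta\,V_c(f)\,.
\end{equation}

We need two bounds on $V_c$. First, $b_cV_c(f)\le\sum_jw_{cj}(f_j-f_c)^2$, and therefore $\sum_cb_cV_c(f)\le2\cE(f)\le4\cE_0(f)$. Second, $V_c(f)=\langle y,f\rangle$ for the vector $y_j=b_j|G_{cj}|^2f_j$, $j\ne c$, which has zero sum. Equation~(\ref{res}) gives $\langle y,\cL_0^{-1}y\rangle\lesssim\theta V_c(f)$, and the Cauchy--Schwarz inequality then gives $V_c(f)\lesssim\theta\,\cE_0(f)$.

By Eq.~(\ref{key}), the martingale increments $\cL_0^{-1/2}{\cal N}\cL_0^{-1/2}$ thus have norm $O(\theta)$ and conditional variance of norm $O(\theta/N)$. Since $\theta\log k$ is smaller than $m^{-2/3}$ by a power of $k$, Freedman's inequality excludes a violation of Eq.~(\ref{b3}). A union bound over the indices proves the claim.

\subsection{Gaussian Amplitudes}
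\label{sec3.2}

We now let all ordinary scatterers be closed, and close the terminals in random order. When $m$ of them are open, let $B$ be the block of $G$ with rows in $P\cup P'$ and columns $B_j$ at the open terminals. Equation~(\ref{ward}) gives
\begin{equation}\label{real}
 A:=\im R=BB^\dagger\,,\qquad \overline B\,S=B\,.
\end{equation}
Put $\Lambda=\log^7k$. By Section~\ref{sec3.1}, with overwhelming probability and for all $m$ above a fixed power of $k$,
\begin{equation}\label{small}
 |B_{rj}|^2\,,\quad|S_{ij}|^2\,,\quad|R_{rr'}-i\delta_{rr'}|^2\ \le\ \Lambda/m\,,
\end{equation}
and, by Eq.~(\ref{mix}),
\begin{equation}\label{gap}
 \sum_{i\ne j}|S_{ij}|^2f_if_j\le o(1)\sum_if_i^2+\frac Cm\Big(\sum_if_i\Big)^2\,.
\end{equation}

To measure the deviation from Wick's rule, we fix $p$ and a set $X$ equal to $P$ or $P'$. We define the multilinear form
\begin{equation}\label{T}
 T(y_1,\ldots,y_p)=\frac1n\sum_{r\in X}\prod_{a=1}^py_a(r)
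 -\sum_{\rm pairings}\ \prod_{\{a,a'\}}\frac1n\sum_{r\in P}y_a(r)y_{a'}(r)\,.
\end{equation}
The second term is absent for odd $p$. We will show that for $m=\lfloor n^{1/(100p)}\rfloor$, with probability $1-o(1)$,
\begin{equation}\label{wick}
 |T(B_{j_1},\ldots,B_{j_p})|\le n^{-1/10}\qquad\text{for all }j_1,\ldots,j_p\,.
\end{equation}
The proof gives the same bound for all lower orders at the same value of $m$.

Put $\widehat B_j=\sqrt m\,B_j$. A {\it pattern} $F$ is a way of filling the slots of $T$. Some pairs of slots are contracted with $A$. The other slots are divided into blocks. Each block carries an index $j$, and each of its slots holds $\widehat B_j$ or its complex conjugate. We write $\|F\|^2$ for the mean of $|F|^2$ over all distinct values of the indices. A block with one slot is called a single, and a pattern is called {\it simple} if all its blocks are singles. The weight $\omega(F)$ is the sum of the squared block sizes. The number of patterns depends only on $p$.

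Put $\rho_{jc}=\sqrt m\,S_{cj}$ and $\tau'=\tau/2i$, so that $\Ex|\tau'|^2=1+O(\Lambda/m)$. One step reads
\[
 \widehat B_j\to\sqrt{1-1/m}\,\big(\widehat B_j+m^{-1/2}\tau'\rho_{jc}\widehat B_c\big)\,,\qquad
 A\to A+\frac2m\re\big(\tau'\widehat B_c\widehat B_c^T\big)\,.
\]
The index $c$ and the surviving indices of $F$ together form a uniformly random tuple of distinct indices. We expand $|F|^2$ in $\tau'$ and $\overline{\tau'}$. Pure powers have mean zero. The terms of order $m^{-3/2}$ and higher are bounded by $\Lambda^Cm^{-3/2}\sum_{\widetilde F}\|\widetilde F\|^2$, which we call the remainder. It includes everything that is left of the change of $A$.

At order $1/m$, the normalization contributes $-\|F\|^2/m$ for every slot in a block. In all other terms of this order, one factor $\widehat B_j$ of $|F|^2$ is replaced by $\rho_{jc}\widehat B_c$, and one conjugate factor is replaced correspondingly. Omitting the prefactor $1/m$, there are four cases.
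\begin{enumerate}
\item Both factors belong to the same single, one in $F$ and one in $\overline F$. The mean of $|\rho_{jc}|^2$ over $j$ is at most $1+O(1/m)$. This term is cancelled by the normalization of that slot.
\item Exactly one of the two factors belonging to some single is replaced. Its index then occurs only in $\rho_{jc}\overline{\widehat B_j}$ or in the conjugate expression. By Eq.~(\ref{real}) the mean over $j$ is $m^{-1/2}\widehat B_c$. The term goes into the remainder.
\item Both factors lie in the same copy of $F$ and form a block of size two. We apply Eq.~(\ref{gap}) to the real and imaginary parts of $F$ as functions of the index of this block. The term is at most $o(1)\|F\|^2+C\|\widetilde F\|^2$, where $\widetilde F$ has $A$ in place of the block and so has lower weight.
\item In all other terms only blocks of size at least two are changed. Moving one slot from such a block into a new block lowers the weight. So does moving two slots into a new block, either from two such blocks or from one block of size at least three. These terms are therefore at most $\frac14\|F\|^2+C\Lambda^2\sum_{\omega(\widetilde F)<\omega(F)}\|\widetilde F\|^2$ altogether.
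\end{enumerate}
In cases 2 and 3 we have added the values of $j$ which coincide with other indices. They contribute only to the remainder.

For a simple pattern cases 3 and 4 do not occur. Any other pattern has at least two slots whose normalization is not cancelled. For the value $F'$ after the step we therefore have
\begin{align}
 m\big(\Ex\|F'\|^2-\|F\|^2\big)\le{}&\Lambda^Cm^{-1/2}\sum_{\widetilde F}\|\widetilde F\|^2\nonumber\\
 &+1_{F\ \rm not\ simple}\Big(-\|F\|^2+C\Lambda^2\sum_{\omega(\widetilde F)<\omega(F)}\|\widetilde F\|^2\Big)\,.
\label{hier}
\end{align}
We combine the patterns into
\[
 Z_m=\sum_{F\ \rm simple}\|F\|^2+m^{-1/4}\sum_{F\ \rm not\ simple}\Lambda^{-3\omega(F)}\|F\|^2\,,
\]
and set $Z_m=0$ once Eq.~(\ref{small}) or~(\ref{gap}) has failed. The damping in Eq.~(\ref{hier}) outweighs the growth of $m^{-1/4}$. All other terms are $O(\Lambda^{-1}+\Lambda^Cm^{-1/4})Z_m$. Consequently
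\[
 \Ex Z_{m-1}\le\Big(1+\frac1{m\log k}\Big)\Ex Z_m\,,\qquad\text{and so}\qquad\Ex Z_m\lesssim\Ex Z_n\,.
\]

It remains to bound $Z_n$. At $m=n$ every pattern is at most $\Lambda^C$. Equation~(\ref{small}) gives $A_{rr}=1+O(\sqrt{\Lambda/n})$ and $\|A\|/n\lesssim\sqrt{\Lambda/n}$. If a pattern contains only contractions with $A$, the first term in Eq.~(\ref{T}) cancels the pairing which follows these contractions, up to $O(\sqrt{\Lambda/n})$. Every other pairing contains a factor $\Tr(A/n)^l$ with $l\ge2$, which is equally small.

If a simple pattern contains a single with index $j$, each of its terms has the form $n^{-1}\sum_rh(r)\widehat B_j(r)$, where $h$ does not depend on $j$ and $|h|\le\Lambda^C$. The mean square over $j$ is at most $\Lambda^C\|A\|/n$.

Thus $\Ex Z_m\le\Lambda^Cn^{-1/4}$. Every tuple in Eq.~(\ref{wick}) is a value of some pattern $F$. Since $\|F\|^2$ is a mean over at most $m^p$ tuples, we have $|T(B_{j_1},\ldots,B_{j_p})|^2\le\|F\|^2\le\Lambda^Cm^{1/4}Z_m$. Markov's inequality gives Eq.~(\ref{wick}).

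\section{The Level Correlations}
\label{sec4}

We identify the eigenphases at fixed energy in Section~\ref{sec4.1}. In Section~\ref{sec4.2} we show that they move rigidly with the energy, which transfers the result to the levels.

\subsection{Emergence of the Circular Ensemble}
\label{sec4.1}

We fix $p$, choose $m$ as in Eq.~(\ref{wick}), and close the last $m$ terminals at once. This adds $BWB^T$ to $R$, where $W=-2i(S+e^{i\varphi})^{-1}$. The eigenphases of $e^{-i\varphi}S$ have uniform mean density, so $\|W\|\le m^2$ with probability $1-O(1/m)$. The final matrix, again called $R$, is real. Taking real parts and using Eqs.~(\ref{real}) and~(\ref{small}), we obtain
\begin{equation}\label{lowrank}
 R=Y+o(1)\,,\qquad Y=B\widetilde WB^T\ \text{real symmetric}\,,\qquad\|\widetilde W\|\le m^2\,,
\end{equation}
where the error is uniform in the entries.

Let $R_P$ be the block on $P$. With $K$ as in Section~\ref{sec2.2}, Eq.~(\ref{rot}) reads $R_P=(\cos\alpha\,K-\sin\alpha)(\cos\alpha+\sin\alpha\,K)^{-1}$. Therefore
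\begin{equation}\label{U}
 U:=-\frac{1+iR_P}{1-iR_P}=-e^{-i\alpha}S_P\,e^{-i\alpha}\,.
\end{equation}
Here $S_P$ is the scattering matrix with the probes open and everything else closed. It does not depend on $\alpha$. We write the eigenvalues of $U$ as $\exp(2\pi iy_j/n)$ with $|y_j|\le n/2$. Those of $R_P/n$ are then
\[
 x_j=-n^{-1}\cot(\pi y_j/n)\,.
\]
By invariance under a common shift of the $\alpha_r$, the $y_j$ have mean density exactly one. The mean density of the $x_j$ is thus at most $1/(\pi x^2)$. It follows that $\max|x_j|$ and $\sum x_j^2$ are tight, and that
\begin{equation}\label{tail}
 \Ex\sum_{|x_j|\le\eta}x_j^2\lesssim\eta\,.
\end{equation}
Moreover, $\sum x_j$ is a standard Cauchy variable. To see this, apply the mean value theorem to the analytic function $in^{-1}\Tr(1+wU)(1-wU)^{-1}$ on the disc $|w|<1$. It has positive imaginary part and equals $i$ at $w=0$.

We now fix $\nu$ and draw $\nu$ probes independently and uniformly. They are distinct with probability $1-o(1)$. Let $R^{(\nu)}$ and $Y^{(\nu)}$ be the corresponding submatrices. We average a product of at most $p/2$ entries of $Y^{(\nu)}$ over the choice of the probes. By Eqs.~(\ref{wick}) and~(\ref{lowrank}), Wick's rule applies to each probe, with a total error $O(m^{2p}n^{-1/10})=o(1)$.

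The result is a polynomial in the traces $\Tr(Y_P/n)^l$, which differ from $\sum x_j^l$ by $o(1)$ in probability. The same polynomial in the $\sum x_j^l$ is the corresponding moment of
\begin{equation}\label{gauss}
 \widehat R=\sum_jx_j\,\zeta_j\zeta_j^T\,,
\end{equation}
where the $\zeta_j$ are independent standard Gaussian vectors in $\mathbb{R}^\nu$. Since $p$ is arbitrary, all conditional moments of $R^{(\nu)}$ and $\widehat R$ agree up to $o(1)$ in probability. For bounded $|\sum x_j|$ and $\sum x_j^2$, the entries of $\widehat R$ have uniformly bounded exponential moments near zero. Hence the two laws approach each other.

Consider any limit law of $U^{(\nu)}=-(1+iR^{(\nu)})(1-iR^{(\nu)})^{-1}$. By Eq.~(\ref{gauss}), it is invariant under $U^{(\nu)}\to VU^{(\nu)}V^T$ for real orthogonal $V$. It is also invariant for diagonal unitary $V$, because Eq.~(\ref{U}) holds equally for the $\nu$ chosen probes, with the other probes regarded as closed scatterers. These two groups generate the unitary group. The only invariant law on symmetric unitary matrices is the COE. Thus $U^{(\nu)}$ converges to the COE of dimension $\nu$, and so does the corresponding transform of $\widehat R$.

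Finally, the spectrum of $\widehat R/\nu$ approximates the $x_j$ for large $\nu$, uniformly in $E$. The number of terms with $|x_j|>\eta$ is tight, and their vectors $\zeta_j/\sqrt\nu$ become orthonormal. The remaining terms have a conditional mean squared Hilbert--Schmidt norm of at most
\[
 2\sum_{|x_j|\le\eta}x_j^2+\frac1\nu\Big(\sum_{|x_j|\le\eta}x_j\Big)^2\,.
\]
This is small in probability by Eq.~(\ref{tail}) and tightness. We let first $E\to\infty$, then $\nu\to\infty$, then $\eta\to0$, and conclude that
\begin{equation}\label{phases}
 \{y_j\}\ \text{ converges in distribution to }\ {\rm Sine}_1\,.
\end{equation}

\subsection{From Eigenphases to Levels}
\label{sec4.2}

We now vary the energy, $E'=E+4\pi s/|\Omega|$, and follow the eigenphases $y_j(s)$ continuously. Let $\xi_j$ be the real eigenvectors of $R_P$ with $\sum_r\xi_j(r)^2=n$. We extend $R(x,r)$ to all $x\in\Omega$ by treating $x$ as a site of strength zero, and define
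\[
 u_j(x)=-\sin(\pi y_j/n)\sum_{r\in P}R(x,r)\,\xi_j(r)\,.
\]
Up to a phase, this is the scattering state with incoming amplitudes $e^{-i\alpha}\xi_j$ at the probes. A common shift of the $\alpha_r$ therefore translates the $y_j$ and leaves the $u_j$ unchanged up to sign. If $y_j(s)=0$, then $s$ is an unfolded level and $u_j$ is its eigenfunction. First order perturbation theory for $R_P$ gives the velocities
\begin{equation}\label{vel}
 \dot y_j=\frac{dy_j}{ds}=\frac1{|\Omega|}\int u_j^2\,dx\,.
\end{equation}

Fix $M\ge4$ and $s$, and consider the eigenphases with $|y_j|\le M$. For them $1/|x_j|\lesssim M$. We put $\beta=\widetilde WB^T\xi_j/(nx_j)$, with $\xi_j$ extended by zero to $P'$. Then $|\beta|\lesssim m^2$. By Eq.~(\ref{lowrank}), the real vector $B\beta$ equals $\xi_j+o(1)$ on $P$ and $u_j+o(1)$ on $P'$.

Equation~(\ref{wick}) with $X=P'$ now shows that the moments of $u_j$ over $P'$ tend to those of a standard Gaussian. The error from $T$ is $O(m^{3p}n^{-1/10})=o(1)$. The points of $P'$ are a uniform sample which is independent of the $u_j$, and the number of indices $j$ is tight. By the law of large numbers, the value distribution of each $u_j$ on $\Omega$ converges weakly to the standard Gaussian, in probability. Fatou's lemma and Eq.~(\ref{vel}) give $\dot y_j\ge1-o(1)$.

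The number of $y_j$ in $[-M,M]$ has mean $2M$ and converges in law to a variable with the same mean. It is therefore uniformly integrable, and
\begin{equation}\label{lower}
 \Ex\sum_{|y_j|\le M}(1-\dot y_j)_+\to0\,.
\end{equation}
On the other hand, by shift invariance, $\Ex\sum_{|y_j|\le M}\dot y_j$ equals $2M$ times the mean density of zero crossings at $s$. Each crossing is a level, so Eq.~(\ref{weg}) bounds this by $2M(1+o(1))$ after averaging over $s$. Together with Eq.~(\ref{lower}) and dominated convergence, this yields
\begin{equation}\label{rigid}
 \Ex\Delta\to0\,,\qquad\Delta=\int_{-M}^Mds\sum_{|y_j(s)|\le M}|\dot y_j(s)-1|\,.
\end{equation}

Suppose $\Delta<1$. Any eigenphase which meets $[-M/4,M/4]$ for some $|s|\le M/4$ then satisfies $|y_j(s)-y_j(0)-s|\le\Delta$ throughout this range of $s$. The zero crossings lie within $\Delta$ of the points $-y_j(0)$. By Eq.~(\ref{phases}) and reflection symmetry, they converge to ${\rm Sine}_1$. This process already has density one, so Eq.~(\ref{weg}) leaves room only for $o(1)$ further levels on average in any bounded interval. This proves statement~(i).

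For statement~(ii), fix $\eta>0$. Call $u_j$ bad if $|\dot y_j-1|>\eta$, or if its value distribution has L\'evy distance more than $\eta$ from the Gaussian. By shift invariance again, the mean number of crossings in $[-M,M]$ with a bad eigenfunction is
\[
 \frac1{2M}\int_{-M}^Mds\ \Ex\sum_{|y_j|\le M}\dot y_j\,1_{u_j\ \rm bad}\,.
\]
This tends to zero by Eq.~(\ref{rigid}), the Gaussian limit found above and uniform integrability. The proof of the theorem is complete, subject to the estimates in the appendices.

\section{Summary and Conclusion}
\label{sec5}

We have proved that a billiard of fixed $C^{1,1}$ shape with randomly distributed point scatterers has GOE level statistics in the diffusive range~(\ref{range}). Compared with Ref.~\cite{GS}, there is no average over the shape, no assumption on the amplitudes and no truncation to finite rank. The positions may even be frozen. The orthogonal ensemble appears in place of the unitary one because the Hamiltonian~(\ref{ham}) is time reversal invariant. The eigenfunctions near $E$ have Gaussian value distributions, so none of them is localized. The band edges studied in Ref.~\cite{GS} belong to the finite rank model and have no counterpart here.

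The result has limitations. It uses the Cauchy law, and does not cover scatterers of equal strength. It is a convergence in distribution, and we have not proved convergence of the higher moments of the level counts. Corners, magnetic fields and the ballistic regime are not treated. The exponent $15/16$ comes from the crude treatment of the wall in Appendix~\ref{appA}, and we do not expect it to be optimal.

\appendix

\section{The Green Function of the Empty Billiard}
\label{appA}

In the appendices $\delta>0$ may decrease from line to line. Let $\im z=t$ and $E/2\le\re z\le3E/2$. Let $\Gamma(x,y)$ be the kernel of $4(H_0-z)^{-1}$. Its counterpart in the plane is $\Gamma_0(\rho)=iH_0^{(1)}(\sqrt z\rho)$, where $\rho=|x-y|$ and $H_0^{(1)}$ is the Hankel function. It has bounded imaginary part and satisfies
\[
 |\Gamma_0(\rho)|\lesssim(k\rho)^{-1/2}e^{-\rho/3\ell}\,,\qquad
 |\Gamma_0'(\rho)|\lesssim(k+1/\rho)\,e^{-\rho/3\ell}\,.
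\]
The first bound is sharp up to a constant for $1/k\le\rho\le\ell$.

If $y$ lies within a small fixed distance of the wall, let $y^*$ be its mirror image in the tangent at the nearest boundary point. We write
\begin{equation}\label{image}
 \Gamma(x,y)=\Gamma_0(|x-y|)-\Gamma_0(|x-y^*|)+e(x)\,,
\end{equation}
and omit the image term for all other $y$. A $C^{1,1}$ wall has interior and exterior tangent discs of a fixed radius. Hence $y^*\notin\overline\Omega$ and $|x-y^*|\ge\rho/3$ in $\Omega$. A boundary point $x$ lies within $O(\rho^2)$ of the tangent, so $|x-y^*|=\rho+O(\rho^2)$ there. On the wall we thus have $|e|\lesssim k\ell^2e^{-\rho/10\ell}$.

Let $e_0$ solve $(k^2-\Delta)e_0=0$ with the same boundary values. The function $\exp(-\sqrt{\rho^2+\ell^2}/10\ell)$ is a supersolution. By the maximum principle, $|e_0|\lesssim k\ell^2$ and $\|e_0\|_2\lesssim k\ell^3$. Moreover,
\[
 e-e_0=(z+k^2)(H_0-z)^{-1}e_0=(z+k^2)(H_0+k^2)^{-1}e\,.
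\]
We use $\|(H_0-z)^{-1}\|\le1/t$ in the first form. In the second we use that the kernel of $(H_0+k^2)^{-1}$ is dominated by the free one, whose $L^2$ norm is $O(1/k)$. This gives
\begin{equation}\label{err}
 \|e\|_2\lesssim g^4/k^2\,,\qquad\|e\|_\infty\lesssim g^4/k\lesssim g^{-4}\,.
\end{equation}

Put $d\mu=(t/4)\,dx$. For all $y$ we obtain
\begin{equation}\label{ldos}
 \int|\Gamma(x,y)|^2d\mu(x)=\im\Gamma(y,y)\lesssim1\,.
\end{equation}
For $z=E+it$, and points at distance at least $d$ from each other and from the wall,
\begin{equation}\label{gam}
 \Gamma(r_i,r_j)=i\delta_{ij}+O(E^{-\delta})\,,
\end{equation}
with the regular part on the diagonal.

Let $\Omega_h$ be the layer of width $h\le\ell$ along the wall. It meets a disc of radius $\rho$ in an area $O(\rho\min(\rho,h))$. Equations~(\ref{image}) and~(\ref{err}) then give, uniformly in $y$,
\begin{align}
 \int_{\Omega_d}|\Gamma(x,y)|\,d\mu(x)&\lesssim kd\,g^{-1/2}+g^3d^{1/2}\lesssim E^{-\delta}\,,\label{lay1}\\
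 \int_{\Omega_h}|\Gamma(x,y)|^2d\mu(x)&\lesssim\frac h\ell\log\frac{2\ell}h+o(1)\,.\label{lay2}
\end{align}

\section{The Billiard with All Scatterers Open}
\label{appB}

We show that the open scatterers act like a uniform absorption $t$. Fix $z=E+it$ and split $\Gamma=\Gamma_1+\Gamma_2$ according to
\[
 \Gamma_1=4\,\frac{e^{-(H_0-z)/E}}{H_0-z}\,,\qquad
 \Gamma_2=4\int_0^{1/E}e^{-s(H_0-z)}ds\,.
\]
Let $\lambda_a$ and $\phi_a$ be the eigenvalues and real eigenfunctions of $H_0$. Then $\Gamma_1(x,y)=\Phi(x)^T\,\Xi\,\Phi(y)$, where $\Xi$ is a bounded diagonal matrix and
\[
 \Phi_a(x)=2e^{-\lambda_a/2E}|\lambda_a-z|^{-1/2}\phi_a(x)\,.
\]
The operator ${\cal M}=\int\Phi\Phi^Td\mu$ is diagonal, with entries $te^{-\lambda_a/E}/|\lambda_a-z|\le1$. We have
\[
 \frac{e^{-\lambda/E}}{|\lambda-z|}\lesssim\frac{e^{-\lambda/E}}E
 +\sum_{|j|\le g/2}\frac1{1+|j|}\,\im\frac1{\lambda-z-jt}\,.
\]
The Dirichlet heat kernel is dominated by the free one. Hence Eq.~(\ref{ldos}) gives $|\Phi(x)|^2\lesssim\log k$. Equation~(\ref{lay1}) and Schur's test give $\|\int_{\Omega_d}\Phi\Phi^Td\mu\|\lesssim E^{-\delta}$.

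We use Rudelson's inequality~\cite{Rud,Oli}. For $L$ independent vectors in a Hilbert space with $|X_l|^2\le J$, the sum $\Sigma=\sum X_lX_l^T$ obeys
\[
 \Ex\|\Sigma-\Ex\Sigma\|\lesssim(J\log L\,\|\Ex\Sigma\|)^{1/2}+J\log L\,.
\]
We take $X_l=\sqrt b\,\Phi(r_l)$, so that $J\lesssim b\log k$. The sum over all $L$ points differs from ${\cal M}$ by $O(E^{-\delta})$ in mean norm. The points discarded at the wall contribute $O(E^{-\delta})$.

For the points discarded in close pairs, we split all points at random into two classes. With probability at least $1/4$, such a point is in the first class and has a close partner in the second. It therefore suffices to bound the sum over those points of the first class which lie within $d$ of the second. Given the second class, the conditional mean of this sum is at most
\[
 \frac t{4b}\int_{|h|<d}dh\ \ b\sum_{j\ {\rm in\ second\ class}}\Phi(r_j+h)\Phi(r_j+h)^T\,,
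\]
with $\Phi=0$ outside $\Omega$. Rudelson's inequality, applied to the inner sum for each $h$, bounds the mean norm of this expression by $CLd^2\lesssim E^{-\varepsilon/2}$. A further application to the first class controls the fluctuation about the conditional mean.

Altogether, with probability $1-o(1)$, the retained points satisfy
\begin{equation}\label{samp}
 \Big\|\,b\sum_l\Phi(r_l)\Phi(r_l)^T-{\cal M}\Big\|\le E^{-\delta}\,.
\end{equation}
The entries of ${\cal M}$ with $\lambda_a=E+O(1)$ are of order one. Hence no eigenfunction of $H_0$ at such an energy vanishes at all scatterers. The same then holds for $H$, since such an eigenfunction would also be one of $H_0$.

Let ${\cal X}$ be the $L^2$ space of the disjoint union of the scatterers, each with mass $b$, and of $\Omega$ with the measure $\mu$. The kernel $\Gamma$, with regular parts on the diagonal of the scatterers, acts on ${\cal X}$. Let $y$ be a scatterer or an extra site, and put $\Gamma_y=\Gamma(\cdot,y)$. The function $\psi=G(\cdot,y)$ solves $(H_0-E')\psi=4\delta_y+4ib\sum_l\psi_l\delta_{r_l}$. Equivalently,
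\begin{equation}\label{ls}
 \psi=\Gamma_y+i\,\Gamma{\cal J}\psi\,,
\end{equation}
where ${\cal J}=1$ on the scatterers and ${\cal J}=-1-i(E'-E)/t$ on $\Omega$.

The kernel $\Gamma_2$ has a logarithmic singularity and Gaussian decay on the scale $1/k$. Its regular part at a site is $O(\log k)$. The sites are separated by $d$, and $kd$ is a power of $k$, so the functions $\Gamma_2(\cdot,r_l)$ are orthogonal up to negligible errors. Hence both the norm of $\Gamma_2$ on ${\cal X}$ and $\|\Gamma_2(\cdot,y)\|^2_{\cal X}$ are $O(b\log^2k+1/g)$.

In any expression containing $\Gamma_1{\cal J}\Gamma_1$, the middle factor is the operator in Eq.~(\ref{samp}), up to $O(1/t)$. It follows that $\|\Gamma\|\lesssim1$, $\|\Gamma_y\|_{\cal X}^2\lesssim\log k$, and
\[
 \|\Gamma{\cal J}\Gamma\|+\|\Gamma{\cal J}\Gamma_y\|_{\cal X}+|\Gamma_x^T{\cal J}\Gamma_y|\lesssim E^{-\delta}
\]
for all sites $x$ and $y$. The Neumann series for Eq.~(\ref{ls}) therefore converges, and
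\begin{equation}\label{close}
 \|G(\cdot,y)-\Gamma_y\|_{\cal X}+|G(x,y)-\Gamma(x,y)|\lesssim E^{-\delta}\,.
\end{equation}
Together with Eqs.~(\ref{ldos}) and~(\ref{gam}), this proves Eq.~(\ref{hom}).

\section{The Resistance of the Initial Network}
\label{appC}

We choose a large constant $C_0$ and then a small constant $\eta$. The squares of a grid of mesh $\eta\ell$ which are farther than $C_0\eta\ell$ from the wall are called cells. Two cells are neighbours if their centres are at most $5\eta\ell$ apart. Let ${\cal C}$ be the set of ordinary scatterers in the cells. With overwhelming probability the positions have two properties.

First, each cell contains a number of points of order $g/b$, of which a fraction $o(1)$ is discarded. This follows from Chernoff's bound on exposing the points one at a time, since a new point has a chance $O(Ld^2)$ of landing within $d$ of an earlier one. Removing the $2n\ll g/b$ probes and terminals does not affect these counts.

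Second, for every scatterer $i$, the sum of $b|\Gamma(r_j,r_i)|^2$ over the scatterers $j\ne i$ outside the cells is at most $1/10$. This follows for small $\eta$ from Eq.~(\ref{lay2}) and Bernstein's inequality, conditionally on $r_i$, since each term is $O(b)$. By Eq.~(\ref{close}) and Section~\ref{sec2.3}, every open site then satisfies
\begin{equation}\label{mass}
 \sum_{j\in{\cal C},\,j\ne i}b\,|G^0_{ij}|^2\gtrsim1\,.
\end{equation}

For points in equal or neighbouring cells, the direct term dominates Eq.~(\ref{image}) if $C_0$ is large, so $|\Gamma|^2\gtrsim1/g$. By Eq.~(\ref{close}), each $i\in{\cal C}$ thus has $w_{ij}\gtrsim b^2/g$ for all but a fraction $o(1)$ of the $j$ in any such cell. Any two sites in neighbouring cells have most of these partners in common. We sum the inequality
\[
 (f_i-f_{i'})^2\le2(f_i-f_j)^2+2(f_j-f_{i'})^2
\]
over the common partners $j$ and over the pairs $i,i'$. With $f_Q$ the mean of $f$ over the sites of ${\cal C}$ in the cell $Q$, this gives
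\begin{equation}\label{poin}
 \cE_0(f)\gtrsim\sum_Q\sum_{i\in{\cal C}\cap Q}b\,(f_i-f_Q)^2+g\sum_{Q\sim Q'}(f_Q-f_{Q'})^2\,.
\end{equation}

In the graph of cells with unit conductances, the resistance between any two cells is $O(\log k)$. Indeed, a unit current can be spread from each cell over an interior cone of fixed opening and length, which costs $O(\sum_{j\le1/\eta\ell}1/j)$. It can then be carried through the connected interior at a bounded cost. After subtracting a constant from $f$, we therefore have $\max_Qf_Q^2\lesssim g^{-1}\log k\;\cE_0(f)$.

Put $\tilde f_i=f_Q$ for $i\in{\cal C}\cap Q$. For any other open site, let $\tilde f_i$ be the mean of the $\tilde f_j$, $j\in{\cal C}$, with weights proportional to $|G^0_{ij}|^2$. Jensen's inequality, Eqs.~(\ref{mass}) and~(\ref{poin}), and the bound $a_j\lesssim1$ give
\[
 \sum_ib_i(f_i-\tilde f_i)^2\lesssim\cE_0(f)\,,\qquad
 \max_i\tilde f_i^{\,2}\lesssim\frac{\log k}g\,\cE_0(f)\,.
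\]
In particular the network is connected. By duality, for $y$ with zero sum,
\begin{equation}\label{rough}
 \langle y,\cL_0^{-1}y\rangle\lesssim\sum_i\frac{y_i^2}{b_i}+\frac{\log k}g\,\|y\|_1^2\,.
\end{equation}

It remains to obtain the exact coefficient of the first term. Put $y'_i=\sum_{j\ne i}w_{ij}y_j/D_j^0$. This vector has zero sum and $\|y'\|_1\le\|y\|_1$. By Eq.~(\ref{init}) it also satisfies $|y'_i|\lesssim b_in^{-8}\|y\|_1$. Since $\cL_0(y/D^0)=y-y'$, we have
\[
 \langle y,\cL_0^{-1}y\rangle=\sum_i\frac{y_i^2}{D_i^0}+\sum_i\frac{y_iy_i'}{D_i^0}+\langle y',\cL_0^{-1}y'\rangle\,.
\]
By Eq.~(\ref{rough}), the last two terms are at most $C(n^{-8}+g^{-1}\log k)\|y\|_1^2$. For large $E$ this is less than $n^{-2}\|y\|_1^2$, which proves Eq.~(\ref{res}).

\end{document}
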